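\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bk}{\mathbf k}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\convd}{\xrightarrow{\mathrm d}}

\begin{document}
\title{Convergence of planar maps with arbitrary prescribed face degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a uniform planar map with prescribed face degrees $(k_f)$, with no restriction on their parity or size. We prove that such maps can be rescaled to converge to the Brownian map if and only if the number of vertices tends to infinity and $\max k_f^2=o\big(\sum (k_f-1)(k_f-2)\big)$. The convergence holds for the Gromov--Hausdorff--Prokhorov topology, and the scaling factor is explicit. This removes the bipartite hypothesis from a theorem of Marzouk, and contains the theorem of Addario-Berry and Albenque on odd $p$-angulations. The main step is an invariance principle for two-type labeled trees built from a prescribed set of faces.
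\end{abstract}
\maketitle

\section{Introduction}

\subsection{Random planar maps with given face degrees}
By a \emph{map} we mean a finite connected multigraph drawn on the oriented sphere without crossings, up to deformation. It is \emph{rooted} if an oriented edge is distinguished. Le Gall \cite{LG13} and Miermont \cite{Mie} proved that uniform quadrangulations converge after rescaling to the Brownian map. In this paper we determine exactly which prescriptions of the face degrees lead to the same limit.

A \emph{degree sequence} is the list $\bk=(k_1,\dots,k_F)$ of face degrees of some map with at least three vertices. Such a map has $E=\frac12\sum k_f$ edges and $V=E-F+2$ vertices. Set
\[
\Delta=\max_f k_f,\qquad \sigma^2=\sum_f(k_f-1)(k_f-2).
\]
To define the scaling factor, let $P_m^j(s)$ be the coefficient of $z^j$ in $(z^{-1}+s+z)^m$, and let $Q_m=P^0_m+P^1_m$. We will see that the equation
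\begin{equation}\label{eq:s}
\sum_f\frac{P^0_{k_f-1}(s)}{Q_{k_f-1}(s)}=\frac{Es}{1+s}
\end{equation}
has a unique solution $s\ge0$. Evaluating all polynomials at this solution, put
\begin{equation}\label{eq:Lambda}
\Lambda=\sum_{f:\,k_f\ge3}(k_f-1)(k_f-2)\,\frac{3P^0_{k_f-3}+4P^1_{k_f-3}+P^2_{k_f-3}}{Q_{k_f-1}}.
\end{equation}

\begin{thm}\label{thm:maps}
Let $(\bk_n)$ be degree sequences. Let $\bM_n$ be a uniform rooted map with face degrees $\bk_n$, viewed as its vertex set with graph distance $\dist$ and uniform probability measure $\mu_n$. The following are equivalent.
\begin{enumerate}
\item[(a)] $V_n\to\infty$ and $\Delta_n/\sigma_n\to0$.
\item[(b)] For the Gromov--Hausdorff--Prokhorov topology,
\[
\Big(\bM_n,\Big(\frac{9}{\Lambda_n}\Big)^{1/4}\dist,\mu_n\Big)\convd(M,d^*,\lambda),
\]
where the limit is the Brownian map.
\item[(c)] There are constants $c_n>0$ with $(\bM_n,c_n\dist)\convd(M,d^*)$ for the Gromov--Hausdorff topology.
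\end{enumerate}
\end{thm}

The quantity $\Lambda^{1/4}$ remains the correct scale in the presence of macroscopic faces.

\begin{thm}\label{thm:diam}
If $V_n\to\infty$, then $\Lambda_n^{-1/4}\diam\bM_n$ and its reciprocal are both tight.
\end{thm}

Two earlier results are closest to Theorem~\ref{thm:maps}. Marzouk \cite[Theorem 2]{Mar22}, extending \cite{Mar18}, obtained the equivalence of (a) and (b) when all degrees are even. In that case $s=0$ and $\Lambda=\sum k_f(k_f-2)$. Addario-Berry and Albenque \cite{ABA} proved convergence for $p$-angulations with $p\ge5$ odd and fixed, and for non-bipartite Boltzmann maps with finitely supported weights. Other non-bipartite families known to converge include triangulations \cite{LG13}, uniform maps with a given number of edges \cite{BJM}, and non-separable maps \cite{Stu}. The non-bipartite problem with prescribed degrees is left open in \cite[Section 1.3]{Mar22} and in \cite[Section 7.2]{CKM}. Our proof uses the uniqueness of the Brownian map, through \eqref{eq:reroot} below, and does not reprove it.

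\medskip\noindent\textbf{Remarks.}

\noindent$\star$ If all degrees are at least $3$, then (a) reads $\max k_f^2=o(\sum k_f^2)$. In particular, uniform $p_n$-angulations converge for every sequence $p_n\ge3$, as soon as the number of faces tends to infinity.

\noindent$\star$ For triangulations, $s=\sqrt3-1$ and $9/\Lambda=6/F$, in agreement with \cite{LG13}. For $5$-angulations, $s^4+4s^3+4s^2+4s=2$ and $\Lambda=\frac{3(3s^2+8s+7)}{2(s^2+s+1)}F$.

\noindent$\star$ By conditioning, (b) holds for any random maps that are uniform given their degrees and satisfy (a) in probability. Here $\Lambda_n$ is computed from the random degrees.

\subsection{Labeled trees with prescribed faces}\label{sub:trees}
Fix $\bk$, call the indices $f$ \emph{faces}, and write $m_f=k_f-1$. A \emph{word} for $f$ is an element $\omega_f$ of $\{-1,0,1\}^{m_f}$ with sum $-1$ or $0$. The face has \emph{type R} in the first case and \emph{type S} in the second. The positions of the letters $-1$ are the \emph{R-slots} of $f$, and those of the letters $0$ are its \emph{S-slots}; we say that $f$ \emph{owns} these slots. We also take $V-1$ \emph{leaves} $z_1,\dots,z_{V-1}$, which have type R and no slots. The word ``leaf'' is reserved for these nodes.

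A \emph{$\bk$-tree} consists of a word for each face, together with a rooted tree whose nodes are the faces and the leaves. The root $z_0$ has type R, and each node has exactly one child in each of its slots, of the same type as the slot. Children are ordered by the positions of their slots. We let $\bT$ be a random $\bk$-tree, chosen with probability inversely proportional to its number of R-slots. Section~\ref{sub:bij} shows that $\bT$ encodes a uniform map with face degrees $\bk$.

The \emph{displacement} of the slot at position $x$ of a word $\omega$ is
\[
\delta(x)=\tfrac12\Big(\sum_{i<x}\omega(i)-\sum_{i>x}\omega(i)\Big).
\]
The \emph{label} $\ell(z)$ of a node is the sum of the displacements on the path from the root to $z$. Let $\ell_1,\dots,\ell_{V-1}$ be the labels of the leaves in depth-first order, and let $\ell_0=\ell_V=0$. The label process is defined by $Z_\bT(i/V)=\ell_i$ and linear interpolation.

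Let $\be$ be a standard Brownian excursion, and let $d_\be(x,x')=\be(x)+\be(x')-2\min_{[x,x']}\be$. Given $\be$, let $Z$ be the continuous centered Gaussian process with covariance $\min_{[x,x']}\be$.

\begin{thm}\label{thm:trees}
If $V_n\to\infty$ and $\Delta_n/\sigma_n\to0$, then $(9/\Lambda_n)^{1/4}Z_{\bT_n}\convd Z$ for the uniform topology.
\end{thm}

When all degrees are even, each face has a fixed number of slots. With odd degrees these numbers are random and dependent. Section~\ref{sec:words} expresses their law as a mixture of conditioned product measures and proves estimates that are uniform in $\bk$. Section~\ref{sec:sub} finds the limit of the subtree spanned by finitely many leaves, and Section~\ref{sec:proof} proves Theorem~\ref{thm:trees}. Section~\ref{sec:maps} returns to maps.

We borrow two principles. The first, from \cite{ABA}, is that sampled labels and label oscillations can be controlled after randomizing the order of children. The second, from \cite{Mar22}, is that the tree need only converge in the sense of sampled subtrees, with tightness of the labels coming from the \L ukasiewicz path.

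\section{Words, conditioning and laws of large numbers}\label{sec:words}

\subsection{Definitions and notation}\label{sub:def}
We usually omit the index $n$. The letters $c,C$ denote positive constants that depend only on their subscripts. We write $X=O_P(a)$ if $X/a$ is tight uniformly over all degree sequences, and $(m)_r$ for the falling factorial. Let $J=V-2$, and let $q$ be the number of faces of odd degree; note that $q$ is even.

Let $a_f,\beta_f,U_f$ count the letters $-1,0,+1$ of $\omega_f$, and let $Y_f$ be the indicator that $f$ has type S. Then
\begin{equation}\label{eq:parity}
a_f=U_f+1-Y_f,\qquad \beta_f-Y_f=k_f-2-2U_f .
\end{equation}
Put $\alpha_f=a_fY_f$, $\rho_f=\beta_f(1-Y_f)$ and $D_f=\lfloor m_f/2\rfloor-U_f=\lfloor(\beta_f+1-Y_f)/2\rfloor$. Dropping the subscript $f$ means summing over faces. Thus $Y$ counts S-faces, $\alpha$ counts R-slots of S-faces, and $\rho$ counts S-slots of R-faces. We always have $U+D=J+q/2$.

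For a slot $x$, let $\nu(x)$ be the number of other nonzero letters in its word, and let $j(x)\in\{0,\pm1\}$ be their sum. The \emph{length} of $x$ is
\[
v(x)=\frac{2\nu(x)+j(x)^2}{12}\in\Big[\frac{\nu(x)}6,\frac{\nu(x)}4\Big].
\]
Slots are the edges of $\bT$, so these lengths define a pseudo-distance $d_\bT$ on its nodes.

Give weight $w=1$ to the letters $\pm1$ and weight $w=1/s$ to the letter $0$. With sums running over the slots of $f$, and over ordered pairs of them, set
\begin{equation}\label{eq:WGT}
W_f=\sum_xw(x),\qquad \Gamma_f=\sum_{x\ne x'}w(x)w(x'),\qquad\Theta_f=\sum_xw(x)v(x).
\end{equation}
Note that $v(x)\le W_f$ for each slot $x$ of $f$.

By \eqref{eq:parity}, there are as many S-slots as S-faces exactly when $U=J$. In that case there are $E-Y$ R-slots and $E-Y+1$ nodes of type R. Moreover,
\begin{equation}\label{eq:half}
\text{if $U=J$, then at least $q/2$ odd faces have type S.}
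\end{equation}
Indeed, the numbers $\beta_f-Y_f$ then sum to $0$. They are at least $0$ for even faces, at least $1$ for odd R-faces, and at least $-1$ for odd S-faces.

A \emph{block} is an R-face together with all S-faces connected to it through S-slots. Given words with $U=J$, a $\bk$-tree is built in two steps. First the S-faces are placed in the S-slots without creating a cycle. By the cycle lemma there are $\rho\,(Y-1)!$ ways to do so when $Y\ge1$. Then the blocks and leaves are assembled into a tree, in $(E-Y)!$ ways. Consequently, when $q>0$, the words of $\bT$ have probability proportional to
\begin{equation}\label{eq:law}
\rho\,(Y-1)!\,(E-Y-1)!\,\one_{\{U=J\}}.
\end{equation}
Given the words, the first step is uniform, and given the first step, so is the second.

\subsection{Independent words}
For $s\ge0$ and $y>0$, let $\bP_y$ be the law under which the words are independent and $\omega_f$ has probability proportional to $s^{\beta_f}y^{Y_f}$. A bar denotes the mean under $\bP_1$. Let $\pi_f=\bar Y_f=P^0_{m_f}/Q_{m_f}$, and let $\tau_f$ be the variance of $U_f$ under $\bP_1$.

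For a single word, the density of $\bP_y$ with respect to $\bP_1$ lies between $y$ and $1/y$. Passing from $\bP_1$ to $\bP_y$ therefore changes the variance of a function of one word by a factor in that range. The same holds for the mean of a nonnegative function of one word.

\begin{lem}\label{lem:one}
Let $s,y>0$, let $f$ be a face, and write $m=m_f$.
\begin{enumerate}
\item[(i)] Under $\bP_y$, $U_f$ is distributed as a sum of $\lfloor m/2\rfloor$ independent Bernoulli variables.
\item[(ii)] $\bP_y\{Y_f=0\mid U_f=i\}=\frac{m-2i}{ys(i+1)+m-2i}$ and $\bE_y[\rho_f;U_f=i]=\frac sy\,\bE_y[\alpha_f;U_f=i+1]$.
\item[(iii)] $(s+2)\bar U_f=m-(1+s)(1-\pi_f)$ and $(s+2)\tau_f\ge\bar\rho_f$.
\item[(iv)] $|\Cov_1(U_f,Y_f)|\le\tau_f$ and $|\bE_yU_f-\bar U_f|\le|y-1|\,\tau_f/\min(1,y)$.
\end{enumerate}
\end{lem}
\begin{proof}
The sums of $s^{\beta_f}$ over the words with $U_f=i$ of types S and R are, respectively,
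\begin{equation}\label{eq:pr}
p_i=\frac{m!\,s^{m-2i}}{i!^2(m-2i)!},\qquad r_i=p_i\,\frac{m-2i}{s(i+1)} .
\end{equation}
This gives (ii). It also shows that the generating polynomial of $U_f$ is proportional to
\[
\sum_{i\le m/2}\frac{ys(i+1)+m-2i}{(i+1)!}\cdot\frac{(t/s^2)^i}{i!\,(m-2i)!}.
\]
The polynomial $\sum_i t^i/(i!(m-2i)!)$ has only real zeros, because Hermite polynomials do. By Laguerre's theorem (see \cite{CC}), if $\sum_{i\le d}c_it^i$ has only real zeros, then so do $\sum c_it^i/(i+1)!$ and $\sum h(i)c_it^i$, for any affine $h$ that is positive on $[0,d]$. Hence the generating polynomial has only real zeros, which is (i).

From (ii) we compute
\[
\bE_1[s\alpha_f-\rho_f\mid U_f]=(s+2)U_f-m+(1+s)\bP_1\{Y_f=0\mid U_f\}.
\]
Again by (ii), $s\alpha_f-\rho_f$ has mean $0$ and has covariance $\bar\rho_f$ with $U_f$. Since the last term of the display decreases with $U_f$, (iii) follows.

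Finally, if $U_f'$ is an independent copy of $U_f$, then $|\Cov_1(U_f,Y_f)|\le\frac12\bE_1|U_f-U_f'|\le\tau_f$, because $U_f$ is an integer. Also $\bE_yU_f-\bar U_f=(y-1)\Cov_1(U_f,Y_f)/(1-\pi_f+\pi_fy)$.
\end{proof}

Summing (iii) over faces shows that \eqref{eq:s} is equivalent to $\bar U=J$; by continuity this includes $s=0$. By \eqref{eq:parity} and (iv), $s\,d\bar U/ds=\Cov_1(U,\beta)\le-\tau<0$. Moreover $\bar U$ equals $J+q/2$ at $s=0$ and tends to $0$ as $s\to\infty$. So \eqref{eq:s} has a unique solution, and it is positive exactly when $q>0$. From now on $s$ is this solution, and $b=\sigma/(1+s)$.

Unimodality of binomial coefficients gives $P_m^{j+2}\le P_m^j$ for $j\ge0$. Hence $P_m^j+P_m^{j-1}\le Q_m$ for every $j$, and $(1+s)Q_m\le Q_{m+1}\le(2+s)Q_m$. If we prescribe the letters at $r$ positions of a word, with $r_0$ of them equal to $0$, it follows that
\begin{equation}\label{eq:letters}
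\bP_1\{\text{the prescribed letters occur}\}\le s^{r_0}(1+s)^{-r}.
\end{equation}
Using also $U_f\le U_fa_f$ and $\bar a_f=m_fQ_{m_f-1}/Q_{m_f}$, we obtain
\begin{equation}\label{eq:basic}
J\le b^2,\qquad \tfrac34b^2\le\Lambda\le4b^2,\qquad \bar U_f\ge\frac{m_f}{2+s}-1 .
\end{equation}

For the rest of Section~\ref{sec:words} we assume $q>0$. Put $s_*=\min(s,1/s)$ and $\kappa=\min(\sigma/\Delta,\sigma s_*)$. Then
\begin{equation}\label{eq:small}
1+\frac1s+\frac\Delta{1+s}\le\frac{5b}\kappa .
\end{equation}

\begin{lem}\label{lem:mom}
The following hold.
\begin{enumerate}
\item[(i)] $\bar\Gamma=6\bar\Theta=\Lambda$ and $\bar\rho=s\bar\alpha\le q$.
\item[(ii)] $\sigma s_*\ge c\sqrt{\min(J,q)}$, $\kappa\ge c$, $\bar\alpha\ge cb\kappa$, and $c\le\tau\le\min(J,q)$.
\item[(iii)] For $X\in\{\alpha,\rho,\Gamma,\Theta\}$, we have $\sum_f\bE_1X_f^2\le C\bar X^2/\kappa^2$.
\end{enumerate}
\end{lem}
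\begin{proof}
(i) Write $m=m_f$, and assume $m\ge2$, since otherwise $\Gamma_f=\Theta_f=0$. Mark two slots of $f$. According as two, one or none of them is an R-slot, the remaining letters have sum in $\{1,2\}$, $\{0,1\}$ or $\{-1,0\}$. Therefore
\[
Q_m\bar\Gamma_f=(m)_2\,(3P^0_{m-2}+4P^1_{m-2}+P^2_{m-2}).
\]
R-slots and S-slots contribute equally to $\bar\Theta_f$, as one sees by negating the other letters. For an R-slot we have $j(x)\in\{0,1\}$, so $12v(x)$ is three times the number of letters $+1$ plus the number of other letters $-1$. Therefore
\[
Q_m\bar\Theta_f=\tfrac16(m)_2\,\big(3(P^0_{m-2}+P^1_{m-2})+P^1_{m-2}+P^2_{m-2}\big).
\]
Lemma~\ref{lem:one}(ii) gives $\bar\rho=s\bar\alpha$, and $\rho_f\le2D_f$ gives $\bar\rho\le2\bar D=q$.

(ii) If $s\ge1$, then $\sigma s_*\ge b\ge\sqrt J$. If $s\le1$, we use $D_f\le(\beta_f)_2+\beta_f\one_{\{k_f\text{ odd}\}}$. With \eqref{eq:letters} and Cauchy--Schwarz this gives $q/2\le s^2\sigma^2+s\sigma\sqrt{2q}$, so $\sigma s\ge c\sqrt q$. Since $\Delta\ge3$, we also get $\kappa\ge c$.

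Next, in the notation of \eqref{eq:pr}, with $r_{-1}=0$,
\[
\frac{r_i+r_{i-1}}{p_i}=\frac{m-2i}{s(i+1)}+\frac{si}{m-2i+1}\ge\tfrac12\min(1,ms_*).
\]
This is clear for $i\in\{0,m/2\}$, and otherwise the two summands have product at least $1/4$. Summing over $i$ yields $P^1_m/Q_m\ge c\min(1,ms_*)$. Hence
\[
\bar\alpha=\sum_{f:\,m_f\ge2}\frac{m_fP^1_{m_f-1}}{Q_{m_f}}\ge\frac{c\,\sigma^2}{1+s}\min(1/\Delta,s_*)=cb\kappa .
\]
Lemma~\ref{lem:one}(iii) now gives $\tau\ge s\bar\alpha/(s+2)\ge c\kappa\sigma s_*\ge c$. Lemma~\ref{lem:one}(i) gives $\tau_f\le\min(\bar U_f,\bar D_f)$, and so $\tau\le\min(J,q)$.

(iii) Both $\Gamma_f$ and $\Theta_f$ are at most the sum of $w(i)w(i')$ over all ordered pairs of distinct positions in $\omega_f$. The square of this sum has at most $C(m_f)_r$ terms involving exactly $r\in\{2,3,4\}$ positions. By \eqref{eq:letters}, each has mean at most $C(1+1/s)^{4-r}(1+s)^{-r}$. Summing over $f$ and using \eqref{eq:small} gives the bound $Cb^4/\kappa^2$.

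If $X_f$ is $\alpha_f$ or $\rho_f/s$, then $X_f^2\le\Gamma_f+(1+1/s)X_f$. So $\sum_f\bE_1X_f^2\le C(b^2+b\bar\alpha/\kappa)\le C\bar\alpha^2/\kappa^2$.
\end{proof}

\subsection{The words of the random tree}
We now transfer these estimates to the law \eqref{eq:law}. The symbols $\bP$ and $\bE$ without subscript refer to $\bT$.

\begin{prop}\label{prop:words}
Suppose $q>0$.
\begin{enumerate}
\item[(i)] For $X\in\{\alpha,\rho,\Gamma,\Theta\}$, we have $X/\bar X=1+O_P\big(\kappa^{-1}+\min(J,q)^{-1/2}\big)$.
\item[(ii)] $\bar\rho/\rho=O_P(1)$ and $\max_fW_f=O_P(b/\sqrt\kappa)$.
\item[(iii)] For any given face $f$, $U_f=\bar U_f+O_P(1+\bar U_f^{1/2})$.
\item[(iv)] For $K\ge2$ and any event $A$ determined by the words,
\[
\bP(A)\le C/K+C_K\,q^{1/4}\sup_{1/K\le y\le K}\bP_y(A)^{1/2}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
We use three standard facts about a sum of independent Bernoulli variables with variance $t$. Its law is log-concave, its atoms have mass at most $C/\sqrt t$, and its fourth central moment is at most $t+3t^2$.

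\smallskip\noindent\emph{Step 1: a mixture.} Let $u=s/(1+s)$, and set $\pi_i=0$ for the $J$ indices $F<i\le E$. By \eqref{eq:s}, the numbers $\pi_1,\dots,\pi_E$ have average $u$. Define
\[
x_i=\frac{1-\pi_i+\pi_iy}{1-u+uy},\qquad\phi(y)=\prod_{i=1}^Ex_i,\qquad H=\sum_{i=1}^E(\pi_i-u)^2 .
\]
The Beta integral shows that $(Y-1)!(E-Y-1)!=(E-1)!\int_0^\infty(sy)^Y(1+sy)^{-E}\,dy/y$. So \eqref{eq:law} is the law of $\omega$ in a pair $(y,\omega)$ with distribution
\begin{equation}\label{eq:mix}
\mathcal N^{-1}\,\phi(y)\,\rho\,\one_{\{U=J\}}\,\bP_y(d\omega)\,\frac{dy}y,
\end{equation}
where $\mathcal N$ is a normalizing constant.

Since $\sum x_i=E$, we have $\phi=\prod\psi(x_i)$ with $\psi(x)=xe^{1-x}\le1$. Also $x_i-1=(\pi_i-u)(y-1)/(1-u+uy)$. It follows that
\begin{equation}\label{eq:phi}
\phi(y)\ge e^{-CH(y-1)^2}\ \text{ on }[\tfrac12,2],\qquad\phi(y)\le e^{-c_KH(y-1)^2}\ \text{ on }[\tfrac1K,K].
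\end{equation}
For even $m$ we have $P^0_m-P^1_m=\frac1\pi\int_0^\pi(s+2\cos t)^m(1-\cos t)\,dt\ge0$. Thus $\pi_f\ge1/2$ for odd faces. Pairing odd faces with indices $i>F$ gives
\begin{equation}\label{eq:H}
8H\ge\min(J,q)\ge\tau .
\end{equation}

\smallskip\noindent\emph{Step 2: the normalizing constant.} Let $|y-1|\le\epsilon/\sqrt H$, where $\epsilon$ is a small absolute constant. By Lemma~\ref{lem:one}(iv) and \eqref{eq:H}, $|\bE_yU-J|\le C\epsilon\sqrt\tau$. Under $\bP_y$ the variance of $U$ is comparable to $\tau$, and its fourth central moment is at most $C\tau^2$, since $\tau\ge c$. For small $\epsilon$, both $\bP_y\{U>J\}$ and $\bP_y\{U<J\}$ are therefore at least $c$. By Chebyshev's inequality there is an atom of mass at least $c/\sqrt\tau$ on each side of $J$. Log-concavity then gives $\bP_y\{U=J\}\ge c/\sqrt\tau$.

As $U-U_f$ is log-concave, the law of $U_f$ given $U=i$ increases stochastically with $i$ (Efron \cite{Efr}). By Lemma~\ref{lem:one}(ii), $\bE_y[\rho\mid U=i]$ is thus nonincreasing in $i$, and $\bE_y[\alpha\mid U=i]$ is nondecreasing. Hence
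\[
\bE_y[\rho\mid U=J]\ge\bE_y[\rho;U\ge J]=\frac sy\,\bE_y[\alpha;U>J]\ge\frac sy\,\bE_y[\alpha]\,\bP_y\{U>J\}\ge c\bar\rho .
\]
Integrating over these values of $y$ and using \eqref{eq:phi}, we get $\mathcal N\ge c\bar\rho/\sqrt{\tau H}$.

\smallskip\noindent\emph{Step 3: the tails of $y$.} Let $y\notin[1/2,2]$. Each $x_i$ is monotone in $y$, so $\psi(x_i)\le e^{-c(\pi_i-u)^2}$. For any faces $f$ and $g$,
\[
\psi(x_f)\,\bE_y\rho_f\le e\,x_E\,\bar\rho_f,\qquad\psi(x_g)\,\bE_yY_g\le e\,y\,x_E .
\]
Suppose $y<1/2$. By \eqref{eq:half}, $\rho_f\one_{\{U=J\}}\le\frac2q\sum_g\rho_fY_g$, where $g\ne f$ runs over odd faces. Therefore
\[
\phi(y)\,\bE_y[\rho_f;U=J]\le C\bar\rho_f\,y\,x_E^2\psi(x_E)\,e^{-c(H-3)}\le C\bar\rho_f\,y\,e^{-cH}.
\]
Suppose $y>2$, and choose an odd face $g\ne f$. Then $x_E\le2x_g/y$, and so
\[
\phi(y)\,\bE_y\rho_f\le C\bar\rho_f\,y^{-1}x_g\psi(x_g)\,e^{-c(H-2)}\le C\bar\rho_f\,y^{-1}e^{-cH}.
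\]
Together with Step 2 and \eqref{eq:H}, these bounds show that for $K\ge2$,
\begin{equation}\label{eq:tail}
\bP\{y\notin[1/K,K]\}\le C\sqrt{\tau H}\,e^{-cH}/K\le C/K .
\end{equation}

\smallskip\noindent\emph{Step 4: removing the conditioning.} For $y\in[1/K,K]$, write $\|X\|_p^p=\sqrt\tau\,\bE_y[|X|^p;U=J]$. By \eqref{eq:mix}, \eqref{eq:phi} and Step 2,
\begin{equation}\label{eq:transfer}
\bE\big[|X|;\,y\in[1/K,K]\big]\le C_K\int_{1/K}^K\sqrt H\,e^{-c_KH(y-1)^2}\,\|X\rho/\bar\rho\|_1\,dy .
\end{equation}
Call a set $G$ of faces \emph{light} if $\sum_{f\in G}\tau_f\le\tau/2$. In that case the atoms of $\sum_{f\notin G}U_f$ have mass at most $C_K/\sqrt\tau$. So $\|X\|_p^p\le C_K\bE_y|X|^p$ whenever $X$ depends only on the words in a light set.

We claim that every face $f$ satisfies
\begin{equation}\label{eq:Uf}
\|U_f-\bar U_f\|_4\le C_K\big(1+\sqrt{\tau_f}+|y-1|\tau_f\big).
\end{equation}
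If $\{f\}$ is light, this follows from Lemma~\ref{lem:one}(i) and (iv). Otherwise the other faces form a light set of total variance less than $\tau_f$. We then argue in the same way with $\sum_{g\ne f}(\bar U_g-U_g)$, which equals $U_f-\bar U_f$ when $U=J$.

Now $W_f\le U_f+1+(2D_f+1)/s$ and $\tau_f\le\min(\bar U_f,\bar D_f)$. By \eqref{eq:letters}, both $\bar U_f$ and $\bar D_f/s$ are at most $\Delta/(1+s)$. Hence \eqref{eq:Uf} and \eqref{eq:small} give $\|W_f\|_4\le C_Kb/\kappa$.

List the faces by decreasing $\tau_f$, set aside the first one $f_0$, and deal the others alternately into two sets. Both sets are light. Let $X\in\{\alpha,\rho,\Gamma,\Theta\}$. On each of the two sets we apply independence and Lemma~\ref{lem:mom}(iii). For $f_0$ we use the bound on $\|W_{f_0}\|_4$, together with $\Gamma_f,\Theta_f\le W_f^2$ and $\alpha_f,\rho_f/s\le W_f$. This yields
\[
\|X/\bar X-1\|_2\le C_K(|y-1|+1/\kappa).
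\]
In particular $\|\rho/\bar\rho\|_2\le C_K$. Since $W_f\le\sqrt{\Gamma_f}+1+1/s$ and $\max\Gamma_f^2\le\sum\Gamma_f^2$, the same splitting gives $\|\max_fW_f\|_4\le C_Kb/\sqrt\kappa$.

Insert these bounds in \eqref{eq:transfer}, using Cauchy--Schwarz. Integration replaces $|y-1|$ by at most $C_KH^{-1/2}$. With \eqref{eq:H} and \eqref{eq:tail}, we obtain (i), (iii) and the bound on $\max W_f$. Taking $X=\bar\rho/\rho$ and $X=\one_A$ in \eqref{eq:transfer} gives the remaining assertions.
\end{proof}

\section{Subsampling in two-type trees}\label{sec:sub}
Let $X_0=0$, and let $X_1,X_2,\dots$ be independent uniform variables on $[0,1]$, independent of $(\be,Z)$. The aim of this section is the following result.

\begin{prop}\label{prop:sub}
Suppose $V\to\infty$ and $\Delta/\sigma\to0$. Then $\max_xv(x)/\sqrt\Lambda\to0$ in probability, and for each $r\ge1$,
\[
\big(3\Lambda^{-1/2}d_\bT(z_i,z_j)\big)_{0\le i,j\le r}\convd\big(d_\be(X_i,X_j)\big)_{0\le i,j\le r}.
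\]
\end{prop}

\subsection{Line-breaking with two types}
We recall Aldous's construction \cite{Ald}. Let $(t_i,t_i')$ be the points of a Poisson process of unit intensity on $\{0<t<t'\}$, ordered so that $t_1'<t_2'<\cdots$. Start from the segment $[0,t_1']$, and successively attach $(t_i',t_{i+1}']$ at the point $t_i$. The distances between the points $0,t_1',t_2',\dots$ of the resulting tree are distributed as $(2d_\be(X_i,X_j))_{i,j\ge0}$.

For one type, the next lemma is essentially known; see \cite{CP,BR,ADMM}, and \cite{ADGM} for an application to labeled trees. The additional point here is that the explorations of the two types stay synchronized.

\begin{lem}\label{lem:line}
For each $n$, take $s>0$ and a deterministic collection of typed nodes with typed slots of lengths $v(x)\ge0$. Let $T$ be uniform among the trees with root $z_0$ of type R into which they can be assembled, assuming there is one. Define $\alpha,\rho,W_f,\Gamma,\Theta$ as in Section~\ref{sub:def}. Suppose that
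\begin{enumerate}
\item[(i)] $\max_fW_f=o(\sqrt\Gamma)$ and $\max_xv(x)=o(\Theta/\sqrt\Gamma)$;
\item[(ii)] either there is no S-node, or $\rho\sim s\alpha$ and $\alpha/\sqrt\Gamma\to\infty$.
\end{enumerate}
Then for any distinct R-nodes $z_1,\dots,z_r$,
\[
\big(\sqrt\Gamma\,\Theta^{-1}d_T(z_i,z_j)\big)_{0\le i,j\le r}\convd\big(2d_\be(X_i,X_j)\big)_{0\le i,j\le r}.
\]
\end{lem}
\begin{proof}
Here we count each leaf as a block. Given the blocks, we encode their tree by a version of the Foata--Fuchs bijection \cite{FF,ADMM}. Order the blocks in a fixed way, starting with those of $z_1,\dots,z_r$. Starting from the root, take the first block not yet reached as target, write down the R-slots on the path to it from the part already reached, and repeat. This produces an ordering of all R-slots. Every ordering arises exactly once: the first slot lies in the root block, and a path ends just before the next slot that lies in the target or in a block already reached. So the ordering is uniform and independent of the blocks.

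\smallskip\noindent\emph{An exploration.} Read the R-slots in this order. Call a slot a \emph{repeat} if its owner also owns a slot read earlier. Whenever we read a slot that is not a repeat and is owned by an S-node, we next read the S-slot containing that node. The slots read thus form \emph{runs}. A run starts with an R-slot and climbs towards the top of its block, ending with a repeat or with a slot of an R-node. It ends with a repeat exactly when its block has been met before. We stop at the $r$-th repeat.

Suppose no slot of $z_1,\dots,z_r$ is read. The subtree spanned by $z_0,\dots,z_r$ is then obtained as follows. Discard the last run, reverse the others, and concatenate them. Each run ending with a repeat starts a new branch, attached at the owner of that repeat. The $i$-th branch ends at $z_i$.

\smallskip\noindent\emph{A model with clocks.} Give each slot $x$ an independent exponential clock of rate $w(x)/\sqrt\Gamma$. Run the same exploration, but whenever a slot of a given type is required, take the unread slot of that type with the smallest clock. On any bounded time interval, the following hold.
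\begin{enumerate}
\item The pairs of clocks $t<t'$ belonging to a common node converge to a Poisson process of unit intensity. With probability tending to one, no node has three clocks in the interval and $z_1,\dots,z_r$ have none. Indeed, nodes contribute independently, each with probability $O(W_f^2/\Gamma)=o(1)$. The intensity of pairs is $(1+o(1))\sum\Gamma_f/\Gamma$, and the mean number of triples is $O(\max W_f/\sqrt\Gamma)$.
\item The slots of a given type with clock at most $t$ have total length $(t\theta+o_P(1))\Theta/\sqrt\Gamma$, where $\theta$ is the share of that type in $\Theta$.
\item If there are S-nodes, the number of R-slots of S-nodes with clock at most $t$ is $(t+o_P(1))\alpha/\sqrt\Gamma$. So is the number of S-slots of R-nodes with clock at most $t$.
\end{enumerate}
Statements (2) and (3) follow from Chebyshev's inequality, and they are uniform in $t$ by monotonicity.

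A completed run without a repeat contains equally many R-slots of S-nodes and S-slots of R-nodes. The numbers of slots of these two kinds read so far therefore never differ by more than $r+1$. By (3), the clocks of the latest R-slot and the latest S-slot read differ by $o_P(1)$. Thus slots are read in the order of their clocks, up to errors $o_P(1)$.

By (2), the rescaled length read so far equals the current clock up to $o_P(1)$, and each run has rescaled length $o_P(1)$. By (1), the cut points and attachment points converge to those of Aldous's construction. In particular, with probability tending to one, no node owns two slots of the same run, so no cycle is created.

\smallskip\noindent\emph{Comparison.} Without S-nodes the two explorations have the same law. Otherwise let $Y$ be the number of S-nodes, and fix the order of the R-slots. Consider an outcome without cycles in which $l$ S-slots are read, of which $l'<\rho$ belong to R-nodes. Its probability in the clock model is $1/(Y)_l$. By the count in Section~\ref{sub:def}, its probability for $T$ is at least
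\[
\frac{(\rho-l')\,(Y-l-1)!}{\rho\,(Y-1)!}\ge\Big(1-\frac{l'}\rho\Big)\frac1{(Y)_l}.
\]
In the clock model, $l'/\rho$ is of order $1/(s\sqrt\Gamma)$, which tends to $0$ by (i). The two explorations are therefore at total variation distance $o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sub}}
Passing to subsequences, we may assume that $q$ tends to infinity or is constant.

If $q\to\infty$, then $\kappa\to\infty$ by Lemma~\ref{lem:mom}(ii). By Lemma~\ref{lem:mom} and Proposition~\ref{prop:words}, the words satisfy the hypotheses of Lemma~\ref{lem:line} in probability, and $\Theta/\sqrt\Gamma\sim\sqrt\Lambda/6$ in probability. We conclude by conditioning on the words.

If $q=0$, each face has $k_f/2$ R-slots, all of length $(k_f-2)/6$. Hence $\Gamma=\Lambda/4$ and $\Theta=\Lambda/12$. Again $\Theta/\sqrt\Gamma=\sqrt\Lambda/6$, and Lemma~\ref{lem:line} applies with one type.

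Now let $q>0$ be constant. We reduce to one type by a surgery, in the spirit of the treatment of two odd faces by Collet and Fusy \cite{CF}. Lemma~\ref{lem:mom} gives $q\ge s\bar\alpha\ge cs\sigma/(1+s)$, so $s=O(1/\sigma)$ and $s\Delta\to0$. In particular $\max v\le\Delta=o(\sqrt\Lambda)$. Since $0\le P^j_m(s)-P_m^j(0)\le msQ_m(s)$, each term of \eqref{eq:Lambda} is $1+O(s\Delta)$ times its value at $s=0$. The odd faces contribute $O(\Delta^2)$. Therefore
\begin{equation}\label{eq:Leven}
\Lambda\sim\sum_{f\text{ even}}k_f(k_f-2).
\end{equation}

Call a $\bk$-tree \emph{simple} if odd faces have no S-slot and even faces have at most two. For $y\in[1/K,K]$, \eqref{eq:letters} shows that this fails with $\bP_y$-probability at most $K(q\Delta s+\Delta\sigma^2s^3)=o(1)$. Also $\bE_yY\le KEs=o(E)$. By Proposition~\ref{prop:words}(iv), $\bT$ is simple with probability tending to one, and $Y/E\to0$ in probability. The uniform law on $\bk$-trees has density proportional to $1-Y/E$ with respect to the law of $\bT$. So we may replace $\bT$ by a uniform simple tree.

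By \eqref{eq:parity}, in a simple tree all odd faces have type S, and every other S-face has exactly one S-slot. Exactly $q/2$ R-faces have S-slots, and they have two each; call them \emph{forks}. The S-faces thus form $q$ chains, each leading from a fork to an odd face.

For each odd length, fix a bijection from the $\pm1$ words of sum $-1$ to those of sum $+1$ that changes a single letter. One exists by Hall's theorem. In each fork, apply it to the subword of nonzero letters, and detach the subtree in the slot that disappears. Then replace every letter $0$, in every face, by $-1$, and forget the types. We obtain a forest $(T_0,\dots,T_{q/2})$, in which $T_0$ contains the root and the other trees are ordered by the indices of their forks.

This forest belongs to the set $\mathcal F$ of ordered forests of $1+q/2$ trees in which even faces carry $\pm1$ words of sum $-1$ and odd faces carry $\pm1$ words of sum $0$. The surgery is injective. Indeed, by \eqref{eq:parity} and induction, a node has type S exactly when its subtree contains an odd number of odd faces. Detaching subtrees with roots of type R preserves these parities. So the types and the forks can be recovered from the forest.

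Let $\mathcal I\subset\mathcal F$ be the image of the surgery. For a forest in $\mathcal I$, the tree $T_0$ contains a fork, and hence an odd face. Conversely, suppose that all odd faces of a forest in $\mathcal F$ lie in $T_0$, that none is an ancestor of another, and that the subtree they span has no node with three children. Then the parity rule gives $q/2$ forks and $q$ chains, the surgery can be reversed, and the forest is in $\mathcal I$.

Fix an odd face $o$, and take a uniform element of $\mathcal F$. By symmetry, $o\in T_0$ with probability $1/(1+q/2)$. Condition on this event and on the words, and attach $T_1,\dots,T_{q/2}$ to $q/2$ additional slots of $o$. This gives a uniform tree with one type. Give length $(k_f-2)/6$ to the slots of even faces and length $0$ to the other slots.

We apply Lemma~\ref{lem:line} to this tree, marking $z_1,\dots,z_r$ and all odd faces. By \eqref{eq:Leven}, $\Theta/\sqrt\Gamma\sim\sqrt\Lambda/6$. The limit tree is binary, with the marked points at its extremities. Hence, with probability tending to one, no marked node descends from $o$, all marked nodes lie in $T_0$, and the forest belongs to $\mathcal I$.

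By symmetry, it follows that without the conditioning all odd faces lie in one tree with probability tending to one. So the symmetric difference of $\mathcal I$ and $\{o\in T_0\}$ has probability $o(1)$. The convergence of distances therefore also holds for a uniform element of $\mathcal I$.

Finally, the surgery changes lengths only at slots of forks and at R-slots of S-faces. A path from the root uses at most $2q$ such slots. Distances in $T_0$ thus change by $O(q\Delta)=o(\sqrt\Lambda)$, which completes the proof.\qed

\section{Proof of Theorem~\ref{thm:trees}}\label{sec:proof}
Let $\cU$ be the tree $\bT$ considered up to permuting the letters of each word, with subtrees following their slots. Given $\cU$, the words are arranged by independent uniform permutations. Each displacement $\delta(x)$ is then symmetric. Its variance is $v(x)$, because two other letters fall on the same side of $x$ with probability $2/3$.

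If a word has $\nu$ nonzero letters, they form a simple random walk bridge, so the largest absolute displacement in that word has $L^p$ norm at most $C_p\sqrt\nu$. Also $\delta(x)=0$ when $\nu(x)=0$. In particular,
\begin{equation}\label{eq:dmom}
\bE[|\delta(x)|^p\mid\cU]\le C_p\,v(x)^{p/2}.
\end{equation}

Let $\gamma$ be a path determined by $\cU$, of $d_\bT$-length $d$, joining a leaf either to an ancestor or to another leaf. Let $\osc(\gamma)$ be the largest label difference among the nodes of $\gamma$ and their children. For $p\ge2$,
\begin{equation}\label{eq:path}
\bE[\osc(\gamma)^p\mid\cU]^{1/p}\le C_p(1+\sqrt d).
\end{equation}
For the nodes of $\gamma$, this follows from \eqref{eq:dmom} and Burkholder's inequality. For their children, consider a slot $x$ of $\gamma$. If $\nu(x)=0$, all displacements in its word are at most $1$ in absolute value. Otherwise their maximum has $p$-th moment at most $C_pv(x)^{p/2}$, and $\sum_{x\in\gamma}v(x)^{p/2}\le d^{p/2}$.

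The next two lemmas hold for every degree sequence. Write $A$ for the number of R-slots of a block, and put $\Xi=1+\sum_{\text{blocks}}A(A-1)$. Since $\sum(A-1)=V-2$, we have $\Xi\ge V$.

\begin{lem}\label{lem:Xi}
$\Xi=O_P(\Lambda)$.
\end{lem}
\begin{proof}
If $q=0$, then $\Xi=1+\Lambda/4$. Suppose $q>0$. Put $h(x)=1$ for an R-slot $x$. For an S-slot $x$, let $h(x)$ count the R-slots below $x$ in its block. Then $\Xi-1=\sum_f\sum_{x\ne x'}h(x)h(x')$, where $x,x'$ run over the slots of $f$.

Fix a face $f$ with an S-slot. Condition on the words and on the path from $f$ to the top of its block. Consider the S-slots of $f$ together with the S-slots of R-faces that are not on this path. There are at least $\rho$ of them, and the trees of S-faces that they carry are disjoint and exchangeable. For distinct S-slots $x,x'$ of $f$, it follows that $h(x)$ has conditional mean at most $\alpha/\rho$, and $h(x)h(x')$ has conditional mean at most $(\alpha/\rho)^2$. Hence
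\[
\bE[\Xi-1\mid\text{words}]\le\Gamma\max(1,s\alpha/\rho)^2 .
\]
The right side is $O_P(\Lambda)$ by Proposition~\ref{prop:words}(i) and (ii).
\end{proof}

Let $|z|$ be the number of leaves in the subtree rooted at $z$. For $0<t\le1$, let $\Omega(t)$ be the maximum of $|\ell(u)-\ell(z)|$ over nodes $z$ with $|z|\le tV$ and leaves $u$ in the subtree of $z$.

\begin{lem}\label{lem:Omega}
Uniformly in $t$, we have $\Omega(t)=O_P(t^{1/16}\Lambda^{1/4})$.
\end{lem}
\begin{proof}
We first show that the event
\begin{equation}\label{eq:height}
d_\bT(z,u)\le K\,\Xi^{1/2}(|z|/V)^{1/4}\quad\text{for all nodes $z$ and all leaves $u$ below $z$}
\end{equation}
has probability tending to one as $K\to\infty$, uniformly in $\bk$.

List the R-nodes in depth-first order. Record $-1$ for a leaf and $A-1$ for the top of a block, and delete the zeros. This leaves $N\ge V-1$ terms, each at least $-1$, with sum $-1$ and sum of squares $\Xi\ge N$. Given the blocks, the cycle lemma shows that this list is a cyclic shift of a uniform permutation.

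The one-sided Bernstein inequality holds for sampling without replacement, by \cite[Theorem 4]{Hoe}. Apply it to $\theta N\ge1$ consecutive terms of the uniform permutation. For $K\ge1$ it gives
\[
\bP\{\text{their sum is at most }-2K\Xi^{1/2}\theta^{1/4}\mid\text{blocks}\}\le\exp(-K\theta^{-1/4}/3).
\]
Summed over all dyadic intervals, these bounds tend to $0$ as $K\to\infty$. Any cyclic interval is a disjoint union of dyadic intervals, with at most four of each length. So with high probability, every interval of $\theta N$ terms of our list has sum at least $-CK\Xi^{1/2}\theta^{1/4}$.

Consider the R-slots owned by the nodes on the path from $z$ to $u$. Let $r_+$ and $r_-$ count those lying to the right and to the left of the path. The R-nodes below $z$, from $u$ onwards, make up at least $1+r_+$ complete subtrees. They therefore give an interval of at most $2|z|$ terms with sum at most $-1-r_+$. This bounds $1+r_+$. Reversing all words preserves the law of $\bT$, so $r_-$ obeys the same bound.

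Now $\nu(x)-j(x)$ is twice the number of other R-slots of the owner of $x$. Moreover $j(x)=\one_{\{\text{child is R}\}}-\one_{\{\text{owner is R}\}}$, which telescopes along the path. So $4d_\bT(z,u)\le2(r_++r_-)+1$, and our claim about \eqref{eq:height} follows.

The event \eqref{eq:height} and the variable $\Xi$ are determined by $\cU$. Condition on $\cU$ and assume \eqref{eq:height}. Let $t_i=2^{-i}t$. For a leaf $u$, let $u_i$ be the ancestor of $u$ closest to the root with $|u_i|\le t_iV$, and set $u_i=u$ when $t_iV<1$.

Fix $i$ with $t_iV\ge1$. Among the nodes with $|z|>t_{i+1}V$, at most $2/t_i$ have no child with the same property. Choose a leaf $u'$ in the subtree of each, and consider the paths from $u'_i$ to $u'$. If $u$ is any leaf with $u_{i+1}\ne u_i$, then the path from $u_i$ to the parent of $u_{i+1}$ is contained in one of these paths.

By \eqref{eq:path} and \eqref{eq:height}, the largest oscillation of labels between $u_i$ and $u_{i+1}$, over all $u$, therefore has conditional $L^{16}$ norm at most
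\[
C(2/t_i)^{1/16}\big(1+K^{1/2}\Xi^{1/4}t_i^{1/8}\big)\le C_K\,\Xi^{1/4}t_i^{1/16}.
\]
Here we used $\Xi t_i\ge1$. Summing over $i$ and applying Lemma~\ref{lem:Xi} completes the proof.
\end{proof}

Let $I_i$ be the depth-first rank of $z_i$ among the leaves. The ranks form a uniform permutation of $\{1,\dots,V-1\}$. The next proposition contains Theorem~\ref{thm:trees}.

\begin{prop}\label{prop:joint}
If $V\to\infty$ and $\Delta/\sigma\to0$, then
\[
\Big((9/\Lambda)^{1/4}Z_\bT,\ (I_i/V)_{i\ge1},\ \big(3\Lambda^{-1/2}d_\bT(z_i,z_j)\big)_{i,j\ge0}\Big)\convd\Big(Z,\ (X_i)_{i\ge1},\ \big(d_\be(X_i,X_j)\big)_{i,j\ge0}\Big).
\]
\end{prop}
\begin{proof}
\emph{Sampled labels.} Fix $r$ and condition on $\cU$. By Proposition~\ref{prop:sub}, the subtree spanned by $z_0,\dots,z_r$ is binary with probability tending to one. The permutations at its branchpoints give it a uniform planar order, as is also the case for the Brownian tree \cite{Ald}. The displacements at the branchpoints are negligible, since $\max v=o_P(\sqrt\Lambda)$. The other displacements in the subtree are independent of each other and of the planar order. By \eqref{eq:dmom}, Lyapunov's central limit theorem applies on each branch. Thus the order, the rescaled distances and the rescaled labels of the $z_i$ converge jointly to the order of the $X_i$, the $d_\be(X_i,X_j)$ and the $Z(X_i)$.

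\smallskip\noindent\emph{Tightness.} List $z_1,\dots,z_r$ in depth-first order, and add the root at both ends, with ranks $0$ and $V$. Let $\gamma_0,\dots,\gamma_r$ be the paths between consecutive entries. Let $n\to\infty$ and then $r\to\infty$. With probability tending to one, all gaps between consecutive ranks lie between $r^{-3}V$ and $r^{-1/2}V$. By the previous paragraph and the $\frac13$-H\"older continuity of $\be$, with probability tending to one all $\gamma_l$ also have length at most $r^{-1/4}\sqrt\Lambda$.

Let $u$ be a leaf inside the $l$-th gap, and let $z$ be the first node outside the spanned subtree on the path from the root to $u$. Then $|z|\le r^{-1/2}V$, and the parent of $z$ lies on $\gamma_l$. So the oscillation of $Z_\bT$ over this gap is at most $2\Omega(r^{-1/2})+\osc(\gamma_l)$.

By Lemma~\ref{lem:Omega}, the first term is $O_P(r^{-1/32}\Lambda^{1/4})$. For the second, take the maximum of $\osc$ over all paths between two of $z_0,\dots,z_r$ of length at most $r^{-1/4}\sqrt\Lambda$. This family is determined by $\cU$. By \eqref{eq:path}, the maximum has $L^{32}$ norm at most $Cr^{1/16}(1+r^{-1/8}\Lambda^{1/4})$. Since $\Lambda\to\infty$ by \eqref{eq:basic}, the processes $\Lambda^{-1/4}Z_\bT$ are tight.

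\smallskip\noindent\emph{Identification.} In any subsequential limit, the limits of the $I_i/V$ are independent and uniform. By the law of large numbers they are measurable functions of their relative order. The limit of the label process is continuous, so it is determined by its values at these points. The first paragraph therefore identifies the joint law.
\end{proof}

\section{Convergence of random maps with prescribed degrees}\label{sec:maps}

\subsection{The Brownian map}
For $0\le x\le x'\le1$, let
\[
D^\circ(x,x')=D^\circ(x',x)=Z(x)+Z(x')-2\max\Big(\min_{[x,x']}Z,\ \min_{[x',1]\cup[0,x]}Z\Big).
\]
Let $D^*$ be the largest pseudo-distance on $[0,1]$ that is at most $D^\circ$ and vanishes wherever $d_\be$ does. The Brownian map $(M,d^*,\lambda)$ is the quotient of $[0,1]$ by $\{D^*=0\}$, with the induced distance and the image of Lebesgue measure.

We use two known properties. First, $M$ is almost surely homeomorphic to the sphere \cite{LGP,LG13}. Second, by \cite[Corollary 7.3]{LG13},
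\begin{equation}\label{eq:reroot}
D^*(X_1,X_2)\overset{\mathrm d}=Z(X_1)-\min Z .
\end{equation}

\subsection{From trees to maps}\label{sub:bij}
The correspondence below is the iterated slice decomposition of Bouttier and Guitter \cite{BG}; see also \cite{BGM}, and \cite{BDG} for the related blossoming trees. We include a proof to fix conventions.

Given a $\bk$-tree, take a $k_f$-gon for each face $f$. In clockwise order, that is, with the face on the right, its sides are a \emph{base} followed by the letters of $\omega_f$. Give the base the letter $+1$ if $f$ has type R and $0$ otherwise. The letters are then the increments of a height function around the polygon. Glue the base of each non-root face to the side given by its slot.

The result is a disc with a height function, which we normalize to vanish at the midpoint of the base $e$ of the root. The label of any other node is then the height of the midpoint of its slot. The boundary of the disc consists of $V-1$ descending sides, which are the slots of the leaves in depth-first order, and $V-1$ ascending sides. Read from a lowest corner, the heights along the boundary form the contour function of a plane tree $\bt$. Glue the boundary onto $\bt$.

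We obtain a map with numbered faces of degrees $\bk$, in which $\bt$ is a spanning tree rooted at a vertex $v^\bullet$. Heights change by at most one along each edge and decrease along $\bt$ towards $v^\bullet$. Up to a constant, they are therefore the distances to $v^\bullet$. Call an edge \emph{level} if its endpoints are equidistant from $v^\bullet$. The non-level edges correspond to the R-slots.

Let $\mathrm v_i$ be the upper endpoint of the slot of the $i$-th leaf in depth-first order. Then $\mathrm v_1,\dots,\mathrm v_{V-1}$ are the vertices other than $v^\bullet$. Let $\mathrm v_0=\mathrm v_V$ be the upper endpoint of $e$.

\begin{prop}\label{prop:bij}
Once the numbering of the leaves is forgotten, this construction is a bijection from $\bk$-trees to maps with numbered faces of degrees $\bk$, a marked vertex $v^\bullet$ and a marked non-level edge $e$. It has the following properties.
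\begin{enumerate}
\item[(i)] $\dist(\mathrm v_i,v^\bullet)=\ell_i-\min_l\ell_l+1$.
\item[(ii)] For $i\le j$, $\dist(\mathrm v_i,\mathrm v_j)\le\ell_i+\ell_j+2-2\max\big(\min_{l\in[i,j]}\ell_l,\ \min_{l\notin(i,j)}\ell_l\big)$.
\item[(iii)] If $i$ and $j$ are the ranks of the first and last leaves below some node, then $\dist(\mathrm v_i,\mathrm v_j)\le2\max_l|\ell_{l+1}-\ell_l|+4$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a map with $v^\bullet$ and $e$, and let $f_0$ be the face around which $e$ ascends. Preimages correspond to spanning trees $\bt\ni e$, made of geodesics to $v^\bullet$, with the following property. When the dual spanning tree is rooted at $f_0$, each non-level edge outside $\bt$ descends around its parent face. We describe this tree of leftmost geodesics by a potential, as in \cite{EFL}.

Draw the map with $f_0$ as the outer face. Choose an antisymmetric function $\vartheta$ on oriented edges whose clockwise sum around each inner face is $1$. Its sum along a simple cycle is positive if the cycle is clockwise, and negative otherwise. Write $\bt_v$ for the path in $\bt$ from $v$ to $v^\bullet$.

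The cycle closed by an edge outside $\bt$ surrounds its child face. So the property says that each edge $\varepsilon\notin\bt$ from a vertex $v$ down to a vertex $v'$ satisfies $\vartheta(\varepsilon)+\vartheta(\bt_{v'})<\vartheta(\bt_v)$. In other words, among the edges descending from $v$, the one in $\bt$ is the strict maximizer of $\vartheta(\varepsilon)+\vartheta(\bt_{v'})$. Ties cannot occur, since two different choices close a simple cycle. By induction on the height, exactly one tree $\bt$ has the property. It contains $e$, because otherwise $e$ would ascend around its parent face $f_0$.

Property (i) holds because heights are distances, and (ii) bounds the distance in $\bt$. For (iii), the sides below a face form a boundary arc whose endpoints are joined by the base of that face. This arc consists of ascending sides before its first leaf and after its last leaf. Each of these two stretches has length at most $\max_l|\ell_{l+1}-\ell_l|+1$.
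\end{proof}

Take a uniform rooted map with degrees $\bk$, and number its faces uniformly, consistently with $\bk$. Choose $v^\bullet$ uniformly, choose $e$ uniformly among the non-level edges, and forget the root. Each outcome has $2E$ rootings, so its probability is inversely proportional to its number of non-level edges. The corresponding tree, with uniformly numbered leaves, thus has the law of $\bT$. We use this coupling from now on.

\subsection{Convergence of the maps}
We prove that (a) implies (b) in Theorem~\ref{thm:maps}, by the rerooting argument of Le Gall \cite[Section 8]{LG13}. Set $D_n(i/V,j/V)=(9/\Lambda)^{1/4}\dist(\mathrm v_i,\mathrm v_j)$ and interpolate bilinearly.

By Propositions~\ref{prop:joint} and~\ref{prop:bij}(ii) and the triangle inequality, $(D_n)$ is tight in $C([0,1]^2)$. Along a subsequence, we may assume that the convergence in Proposition~\ref{prop:joint} holds almost surely, and that $D_n$ converges uniformly to a continuous pseudo-distance $\tilde D\le D^\circ$.

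We claim that $\tilde D(x,x')=0$ whenever $d_\be(x,x')=0$. The local minima of $\be$ are distinct, and $D^\circ(0,1)=0$. So it suffices to treat $0<x<x'<1$ with $\be>\be(x)=\be(x')$ on $(x,x')$. Given $\epsilon>0$, choose indices with
\[
X_g<x<X_i<X_j<x'<X_h,\qquad X_i-X_g<\epsilon,\qquad X_h-X_j<\epsilon .
\]
Let $z$ be the last common ancestor of $z_i$ and $z_j$. Its rescaled $d_\bT$-distance to the root tends to $\min_{[X_i,X_j]}\be>\be(x)$. The corresponding limits for the pairs $(z_g,z_i)$ and $(z_j,z_h)$ are at most $\be(x)$. For large $n$, neither $z_g$ nor $z_h$ is therefore below $z$.

The first and last leaves below $z$ thus have ranks in $[I_g,I_i]$ and $[I_j,I_h]$. By Proposition~\ref{prop:bij}(iii), the rescaled distance between the corresponding vertices tends to $0$. Letting $\epsilon\to0$ proves the claim. Hence $\tilde D\le D^*$.

For $i\ne j$, given the map, $(v^\bullet,\mathrm v_{I_i},\mathrm v_{I_j})$ is a uniform triple of distinct vertices. So $\dist(\mathrm v_{I_i},\mathrm v_{I_j})$ has the same law as $\dist(\mathrm v_{I_i},v^\bullet)$. By Proposition~\ref{prop:bij}(i) and \eqref{eq:reroot},
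\[
\tilde D(X_i,X_j)\overset{\mathrm d}=Z(X_i)-\min Z\overset{\mathrm d}=D^*(X_i,X_j).
\]
Since $\tilde D\le D^*$, the two agree almost surely at every pair $(X_i,X_j)$, and by continuity $\tilde D=D^*$.

Finally, match the class of $x\in[0,1]$ with the vertex $\mathrm v_{\lceil(V-1)x\rceil}$. This correspondence has distortion tending to $0$, and it couples $\lambda$ with the uniform measure on the vertices other than $v^\bullet$. The vertex $v^\bullet$ is adjacent to one of these and has mass $1/V$. This proves (b), and (b) clearly implies (c).

\subsection{Macroscopic faces}
It remains to prove Theorem~\ref{thm:diam} and that (c) implies (a). By Lemma~\ref{lem:Omega} with $t=1$ and Proposition~\ref{prop:bij}(i), we always have
\begin{equation}\label{eq:diam}
\diam\bM_n=O_P(\Lambda^{1/4}).
\end{equation}

Suppose that $V\to\infty$ and that $\Delta/\sigma$ is bounded away from $0$. Let $f$ be a face of degree $\Delta$. By \eqref{eq:basic}, $\Lambda\to\infty$ and $\liminf\bar U_f/\sqrt\Lambda>0$. Then $U_f/\bar U_f\to1$ in probability, by Proposition~\ref{prop:words}(iii) if $q>0$ and trivially if $q=0$. Given $\cU$, the nonzero letters of $\omega_f$ form a simple random walk bridge with at least $2U_f$ steps. Height differences are lower bounds for distances, so
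\begin{equation}\label{eq:face}
\lim_{\eta\to0}\liminf_{n\to\infty}\bP\{\text{two vertices of $f$ are at distance at least }\eta\Lambda^{1/4}\}=1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
The upper bound is \eqref{eq:diam}. For the lower bound, pass to a subsequence along which $\Delta/\sigma$ either tends to $0$ or stays bounded away from $0$. Use Theorem~\ref{thm:maps}(b) in the first case and \eqref{eq:face} in the second.
\end{proof}

Marzouk \cite{Mar22} observed that a macroscopic face is a topological obstruction to a spherical limit. We use the following form of this observation. For $\eta>0$, let $\mathcal C_\eta$ be the set of all rescalings of maps in which two vertices of some face are at distance at least $\eta$ times the diameter.

\begin{lem}\label{lem:top}
No space in the Gromov--Hausdorff closure of $\mathcal C_\eta$ is homeomorphic to the sphere.
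\end{lem}
\begin{proof}
Suppose that maps $G_n\in\mathcal C_\eta$ converge to a topological sphere $S$. Embed them all in one compact metric space so that the convergence holds in the Hausdorff sense. Along a subsequence, the two distinguished vertices converge to distinct points $x_1,x_2\in S$.

Draw in $S$ the complete graph on five vertices $x_1,\dots,x_5$, without the edge $x_1x_2$. Cut the drawing into five disjoint compact stars $B_i\ni x_i$ and nine disjoint compact arcs $A_{ij}$, so that $A_{ij}$ meets $B_i$ and $B_j$ and no other star.

Fix $\epsilon>0$. Replace each of these pieces by the vertices of $G_n$ within distance $\epsilon$ of it, together with geodesics joining those at mutual distance at most $3\epsilon$. For large $n$, this gives a connected subgraph within distance $4\epsilon$ of the piece. If $\epsilon$ is small, two of these subgraphs meet exactly when the corresponding pieces do.

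The subgraphs for $B_1$ and $B_2$ contain the two distinguished vertices. Joining these by an edge inside their common face gives a planar graph with a $K_5$ minor, which is impossible.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:maps}]
Assume (c). The Brownian map is infinite, so $V\to\infty$. Suppose that $\Delta/\sigma$ is bounded away from $0$ along a subsequence. By \eqref{eq:diam} and \eqref{eq:face}, there is $\eta>0$ such that, far along this subsequence, $(\bM_n,c_n\dist)\in\mathcal C_\eta$ with probability at least $1/2$. By the portmanteau theorem, the Brownian map lies in the closure of $\mathcal C_\eta$ with probability at least $1/2$. This contradicts Lemma~\ref{lem:top}, so (a) holds.
\end{proof}

\end{document}
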